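\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{{\rm P}}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{{\rm wt}}

\begin{document}
\title{The sharp threshold for simple connectivity of\\ multi-parameter random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A random graph becomes connected at a sharply defined value of the edge probability. For random simplicial complexes one asks next when the complex becomes simply connected. In the three models recalled below, the answer has been known only up to a small power of the number of vertices.

The Linial--Meshulam complex \cite{LM} has $n$ vertices, all edges, and each triangle with probability $p$. Babson, Hoffman and Kahle \cite{BHK} showed that it is not simply connected for $p\le n^{-1/2-\epsilon}$, and is simply connected for $p$ slightly above $(3\log n/n)^{1/2}$. The upper bound was lowered in \cite{GW} and \cite{KPS}. Luria and Peled \cite{LP} brought it down to $(1+\epsilon)(27/(256n))^{1/2}$ and conjectured that this value is the sharp threshold.

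For the clique complex of $G(n,p)$, Kahle \cite{K} obtained an upper bound of order $(\log n/n)^{1/3}$. Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii \cite{CPSTZ} improved it to $(1+\epsilon)n^{-1/3}$. The lower bound $n^{-1/3-\epsilon}$ is due to Babson \cite{B} and to Costa, Farber and Horak \cite{CFH}.

Both models are special cases of the multi-parameter model of Costa and Farber, in which vertices, edges and triangles appear with probabilities $p_0,p_1,p_2$. Put $\omega=np_0$. Theorem 7.1 of \cite{CF1} gives simple connectivity when each of $\omega p_1^3$, $\omega p_1^2p_2$ and $\omega p_1^3p_2^2$ exceeds a logarithmic bound. By \cite{CF2}, the fundamental group is nontrivial when $\omega^{1+\epsilon}p_1^3p_2^2\to0$ and $\omega p_1\to\infty$.

In this paper we find the sharp threshold for all values of the parameters. It is the surface
$$\omega\,p_1^3\,\tau^2=\frac4{27},\qquad\mbox{where}\qquad 1-\tau=(1-p_2)\,e^{-5\tau/32}.$$
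Above this surface the complex is simply connected. Below it the fundamental group is infinite, provided that $\omega p_1\to\infty$. In particular, the conjecture of Luria and Peled is true, and the sharp threshold for clique complexes is $(4/(27n))^{1/3}$.

The lower bound occupies \S\S\ref{scount}--\ref{sB}. Its outline comes from \cite{BHK}: control the small subcomplexes, discard redundant triangles, and bound the area of a van Kampen diagram through the level sets of its multiplicity function (compare \cite{O}). There are three new ingredients. Firstly, we count singular 2-complexes with the exact exponential growth rate. Secondly, we cone off the exceptional subcomplexes and so avoid classifying them. Thirdly, we integrate over the level sets of a concave power of the multiplicity, which gains a fixed amount at every branching edge. The upper bound is proved in \S\ref{sA}. As in \cite{LP}, it rests on Tutte's enumeration of triangulations, which we combine with the sprinkling method of \cite{AKS}.

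We use the following notation. The number of $i$-simplexes of $Z$ is $f_i(Z)$, and the degree of an edge is the number of triangles containing it. A pure 2-complex is {\it strongly connected} if any two triangles are joined by a chain of triangles in which neighbours share an edge. We write $x\asymp y$ if $x=O(y)$ and $y=O(x)$. Homology has coefficients in $\mathbb F_2$, and a.a.s.\ means with probability tending to $1$.

\section{The threshold of simple connectivity}

\subsection{The model}
Let $Y\in\Omega_n^r$, $r\ge2$, be the random complex of \cite{CF1} with multi-parameter $(p_0,\dots,p_r)$, which may depend on $n$. We always assume that $\omega=np_0\to\infty$. Only the 2-skeleton matters. Given the vertex set $V$, it is the following complex $Y(V)$. Attach independent Bernoulli variables $\xi$ to the pairs and the triples in $V$, with means $p_1$ and $p_2$ respectively. A pair is an edge if $\xi=1$. A triple is a triangle if $\xi=1$ and its three sides are edges.

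The Chernoff bound gives $|V|=(1+O(\omega^{-1/3}))\omega$ a.a.s. We may therefore condition on $V$, and we write $N=|V|$.

\subsection{The main theorem}
The map $q\mapsto1-(1-p_2)e^{-5q/32}$ is a contraction of $[0,1]$. Let $\tau=\tau(p_2)$ be its fixed point. It is continuous in $p_2$ and satisfies
$$p_2\le\tau\le\tfrac{32}{27}p_2,\qquad \tau(1)=1,\qquad \tau/p_2\to\tfrac{32}{27}\ \mbox{ as }p_2\to0.$$

\begin{theorem}\label{main}
Let $\omega=np_0\to\infty$ and fix $\epsilon>0$.

{\rm (A)} If $\omega p_1^3\tau^2\ge\frac4{27}(1+\epsilon)$ then $Y$ is simply connected, a.a.s.

{\rm (B)} If $\omega p_1^3\tau^2\le\frac4{27}(1-\epsilon)$ then $Y$ is not simply connected, a.a.s. If in addition $\omega p_1\to\infty$, then a.a.s.\ $Y$ contains $4$-cycles, and all but a proportion $o(1)$ of them have infinite order in the fundamental group.

Statement {\rm (B)} also holds with $\epsilon=\omega^{-c}$, for an absolute constant $c>0$.
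\end{theorem}

\begin{corollary}
If $p_2\to0$, the sharp threshold is $\omega p_1^3p_2^2=27/256$. In particular, the Linial--Meshulam complex with $np^2\to x$ is a.a.s.\ simply connected if $x>27/256$, and a.a.s.\ has infinite fundamental group if $0<x<27/256$.
\end{corollary}

\begin{corollary}\label{clique}
The clique complex of $G(n,p)$ with $np^3\to x$ is a.a.s.\ simply connected if $x>4/27$, and a.a.s.\ has infinite fundamental group if $0<x<4/27$.
\end{corollary}

\begin{remark}
For $p_0=p_1=1$ statement (A) is the theorem of \cite{LP}. It is shown in \cite{CPSTZ} that a graph with a weakly $K_3$-saturated spanning tree has a simply connected clique complex, and that $G(n,p)$ has such a tree for $p\ge(1+\epsilon)n^{-1/3}$. Corollary \ref{clique} thus determines the threshold for these trees up to a constant factor. We do not determine what happens when $\omega p_1^3\tau^2\to4/27$, beyond the last sentence of Theorem \ref{main}.
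\end{remark}

\subsection{Triangulations and cores}
Triangulations are simplicial unless stated otherwise. Let $t_k$ be the number of triangulations of a disc with a given boundary 3-cycle and $k$ unlabelled interior vertices. Tutte \cite{T} proved that $t_k\asymp(256/27)^kk^{-5/2}$ and that $T(x)=\sum t_kx^k$ is given by
$$x=\theta(1-\theta)^3,\qquad T=\frac{1-2\theta}{(1-\theta)^3},\qquad 0\le\theta\le\tfrac14.$$
In particular $T(27/256)=32/27$.

Such a triangulation is a {\it core} if it has $j\ge1$ interior vertices and each 3-cycle other than the boundary bounds a triangle. A core has $3j$ interior edges and $2j+1$ triangles. Every triangulation with an interior vertex is obtained from a unique core by subdividing its triangles. Let $s_j$ be the number of cores, and $S(z)=\sum s_jz^j$.

\begin{lemma}\label{series}
The radius of convergence of $S$ is $4/27$. One has $S(4/27)=5/32$, and $S+2zS'\le37/64$ on $[0,4/27]$.
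\end{lemma}
\begin{proof}
The decomposition into cores gives $T=1+T\,S(xT^2)$. Hence at the point $z=\theta(1-2\theta)^2(1-\theta)^{-3}$ we have $S=1-1/T$ and $zS'=\theta/T$. Setting $\theta=1/4$ gives $z=4/27$, $S=5/32$ and $zS'=27/128$. At this point $dz/d\theta=0$ while $d(\theta/T)/d\theta\neq0$, so $S''$ is infinite there.
\end{proof}

Put $\Phi(q)=q\,S(Np_1^3q^2)$. Lemma \ref{series} gives
\begin{equation}\label{deriv}
0\le\Phi'(q)\le37/64\qquad\mbox{whenever}\quad Np_1^3q^2\le4/27.
\end{equation}

\subsection{Fillings}
A {\it filling} of a cycle is a triangulated disc with vertices in $V$ which it bounds. The filling is {\it realised} if $\xi=1$ on all its triangles and interior edges. Let $q_h$ be the probability that a given 3-cycle has a realised filling with at most $h$ triangles.

We need a weighted form of the van den Berg--Kesten inequality \cite{BK}, and we repeat their argument. Suppose we are given $m$ families of sets of variables, each set having a nonnegative weight. Call a set realised if all its variables equal $1$. Let $F_i$ be the largest weight of a realised set in the $i$-th family. Let $F$ be the largest product of the weights of $m$ pairwise disjoint realised sets, one from each family. A maximum over the empty set is $0$.

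\begin{lemma}\label{bk}
$F$ is stochastically dominated by the product of independent copies of $F_1,\dots,F_m$.
\end{lemma}
\begin{proof}
Replace the variables, one at a time, by $m$ independent copies, the $i$-th family using the $i$-th copy. Consider one replacement, of $\xi$ say, and fix $t$ and all other variables. If $F>t$ when $\xi=0$, then $F>t$ after the replacement. If $F>t$ only when $\xi=1$, then this is witnessed by sets of which just one, the $i$-th say, contains $\xi$. After the replacement $F>t$ whenever the $i$-th copy equals $1$. So $\PP(F>t)$ never decreases.
\end{proof}

Let $C$ be a core with $j$ interior vertices, placed in $V$. Fillings of triangles of $C$ are {\it separate} if no two share an interior vertex and their interior vertices lie outside $C$. For a given $h$, let $I_C$ be the event that $\xi=1$ on the interior edges of $C$ and that its triangles have separate realised fillings with at most $h$ triangles each. By Lemma \ref{bk},
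\begin{equation}\label{IC}
\PP(I_C)\le p_1^{3j}q_h^{2j+1}.
\end{equation}

\section{Counting 2-complexes}\label{scount}

In this section we count complexes up to isomorphism. All implied constants are absolute.

\begin{lemma}\label{surf}
At most $(256/27)^{f/2}(2f)^{O(g+1)}$ triangulations of closed connected surfaces have $f$ triangles and Euler characteristic $2-g$.
\end{lemma}
\begin{proof}
We first consider {\it loopless} triangulations, in which multiple edges are allowed. Let $w_\ell$ be the sum of $(2/27)^k$ over the loopless triangulations of an $\ell$-gon, where $k$ is the number of interior vertices. For $\ell=2$ we include the degenerate one in which the two sides are glued. It is classical (see \cite[\S2.1]{AS}) that
$$w_\ell=\frac{(2\ell-4)!}{(\ell-2)!\,\ell!}\Big(\frac94\Big)^{\ell-1}\asymp9^\ell\ell^{-5/2},\qquad w_2=\frac98,$$
and that the terms of $w_2$ with a given $k\ge1$ contribute $O(k^{-5/2})$.

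Take a loopless triangulation of a closed connected surface of characteristic $2-g$, with at most $m$ triangles, rooted at a triangle with ordered vertices. We apply Tutte's peeling procedure. Remove the root. At each later step choose, by a fixed rule, a side of a boundary circle of what remains. If this circle has length $\ell$, one of the following moves occurs.
\begin{enumerate}
\item[(a)] The circle is a degenerate 2-gon, and disappears.
\item[(b)] The triangle on the chosen side has an interior third vertex. Removing it makes the length $\ell+1$.
\item[(c)] The third vertex is on the same circle. Removing the triangle and splitting this vertex gives two circles, of lengths $i+1$ and $\ell-i$, with $1\le i\le\ell-2$.
\item[(d)] The third vertex is on the same circle and one obtains a single circle of length $\ell+1$; or it is on another circle, of length $\ell'$, and one obtains a single circle of length $\ell+\ell'+1$.
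\end{enumerate}
The moves, with the positions and directions of the gluings, determine the triangulation. By Euler's formula the two kinds of move (d) contribute $1$ and $2$ to $g$, so there are at most $g$ of them. Fix their times and data, in one of $(2m)^{O(g+1)}$ ways.

Choose the other moves at random, with probabilities
$$\frac1{w_2},\qquad\frac2{27}\cdot\frac{w_{\ell+1}}{w_\ell},\qquad\frac{w_{i+1}w_{\ell-i}}{w_\ell}$$
for (a), (b), (c). These sum to $1$, by the same decomposition applied to discs. Along the moves of a given triangulation the product of the probabilities telescopes, except that each move (d) leaves a factor $w_\ell/w_{\ell+1}$ or $w_\ell w_{\ell'}/w_{\ell+\ell'+1}$. Each such factor is at least $(2m)^{-O(1)}$. So the triangulation has probability at least $(2/27)^{f_0}(2m)^{-O(g+1)}$. Summing over all these triangulations we obtain
\begin{equation}\label{kraft}
\sum(2/27)^{f_0}\le(2m)^{O(g+1)}.
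\end{equation}

Now take a rooted simplicial triangulation with $f$ triangles. Open each of its $3f/2$ edges into a 2-gon, and insert a loopless triangulation with at most $f$ interior vertices. The result has at most $4f^2$ triangles. It determines the original and the insertions. Indeed, if we turn around $v$, leaving an old triangle through its side $vw$, then the last edge from $v$ to $w$ that we meet before returning is the other side of the 2-gon. So the old triangles can be found one by one from the root.

The triangulations arising from one original contribute to (\ref{kraft}) at least
$$(2/27)^{f/2+2-g}\big(9/8-O(f^{-3/2})\big)^{3f/2}\ge{\rm const}\cdot(27/256)^{f/2}.$$
The lemma follows on taking $m=4f^2$.
\end{proof}

For a pure 2-complex $Z$ let $L^+$ be the number of edges of degree $1$, and put
$$L^-=\sum_e\max(\deg e-2,0),\qquad \kappa=1+L^++L^-+|\chi(Z)|.$$
Then $L:=L^+-L^-=2f_1-3f_2$. A triangle is {\it irregular} if it has an edge of degree other than $2$. There are at most $3\kappa$ irregular triangles.

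\begin{lemma}\label{cplx}
At most $(256/27)^{f/2}(2f)^{O(\kappa)}$ strongly connected complexes have $f$ triangles and a given value of $\kappa$.
\end{lemma}
\begin{proof}
Take the pure complex formed by the regular triangles of $Z$. Split each vertex according to the components of its link, and let $s$ be the number of extra vertices created. We obtain a simplicial surface with at most $9\kappa$ boundary edges. Cone off its boundary circles.

The resulting closed surface $\Sigma$ has at most $f+9\kappa$ triangles. It has at most $3\kappa$ components, because $Z$ is strongly connected. Also $\chi(\Sigma)\ge\chi(Z)+s-O(\kappa)$. Hence $s$, and the sum of the numbers $g+1$ over the components, are $O(\kappa)$. By Lemma \ref{surf} there are at most $(256/27)^{f/2}(2f)^{O(\kappa)}$ possibilities for $\Sigma$. To recover $Z$ we name the cone points, the $s$ identifications and the irregular triangles. This can be done in $(2f)^{O(\kappa)}$ ways.
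\end{proof}

A {\it marking} of a strongly connected complex $Z$ is an ordered list of distinct triangles, each with ordered vertices. It must consist of all irregular triangles and at most four others, and have at least two members if $f_2(Z)\ge2$. A marked complex has no nontrivial automorphisms. A {\it pocket} is a subcomplex which is a disc with three boundary edges and no marked triangle, and whose interior vertices lie in no other triangles of $Z$. Every unmarked triangle is a pocket.

Two pockets $\Delta,\Delta'$ with a common triangle are nested. Indeed, if $\Delta\not\subset\Delta'$, then some edge of $\partial\Delta'$ is interior to $\Delta$. So $\partial\Delta'$ passes through an interior vertex of $\Delta$. It therefore lies in $\Delta$, and bounds a disc $\Delta''\subset\Delta$. The sum $\Delta'+\Delta''$ is a mod 2 cycle of unmarked triangles. All edges of these triangles have degree $2$, so if the cycle were nonzero it would be the whole of $Z$. This is impossible, and so $\Delta'=\Delta''\subset\Delta$.

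Replacing each maximal pocket by a single triangle gives the {\it reduction} of $Z$. No triangle is doubled, for otherwise the two copies would form the whole reduction and at most one triangle would be marked. The reduction has the same $\chi$, $L^+$ and $L^-$. It is {\it reduced}, meaning that all its pockets are single triangles.

\begin{lemma}\label{red}
At most $(27/4)^{f/2}(2f)^{O(\kappa)}$ reduced marked complexes have $f$ triangles and a given value of $\kappa$.
\end{lemma}
\begin{proof}
Subdivide each unmarked triangle of such a complex, using at most $f$ interior vertices for each. The subdivided triangles are the maximal pockets of the result, so different choices give different marked complexes. Give a complex the weight $(27/256)^{f_2/2}$. The complexes obtained from one reduced complex have total weight at least
$$(27/256)^{f/2}\big(32/27-O(f^{-3/2})\big)^{f-O(\kappa)}\ge(4/27)^{f/2}\,2^{-O(\kappa)}.$$
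They all have at most $3f^2$ triangles and the same $\kappa$. By Lemma \ref{cplx} the total weight of all such marked complexes is at most $(2f)^{O(\kappa)}$.
\end{proof}

\section{Small subcomplexes of random complexes}\label{ssmall}

In this section $Y=Y(V)$ and
\begin{equation}\label{sub}
Np_1^3\tau^2=\tfrac4{27}(1-\epsilon),\qquad N^{-c_0}\le\epsilon\le\tfrac12,
\end{equation}
where $c_0>0$ is a sufficiently small absolute constant. Put
$$\mu=1+\epsilon/10,\qquad R=\lceil2\log N/\log\mu\rceil,\qquad K=R^7.$$
Then $K\le N^{8c_0}$ for large $N$. Define $b\in[1/3,1/2]$ by $N^{2b}=\max(Np_1,N^{2/3})$. By (\ref{sub}) we have $N^{2b}/3\le Np_1\le N^{2b}$. Finally, put
$$b^\pm=b\pm\tfrac1{30},\qquad\varphi(Z)=\chi(Z)+b^+L^+(Z)-b^-L^-(Z).$$

\begin{proposition}\label{small}
The following hold a.a.s.

{\rm (i)} Every strongly connected $Z\subset Y$ with $f_2(Z)\le K$ satisfies $f_2(Z)\le R\max(1,\varphi(Z))$.

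{\rm (ii)} At most $N^{8b-1/10}$ of the $4$-cycles of $Y$ lie in a strongly connected $Z\subset Y$ with $f_2(Z)\le K$ and $\varphi(Z)\le1+4b^+$.
\end{proposition}

We first treat a single pocket. Let $G$ be the expectation of the largest value of $\mu^{f_2(\Delta)}$ over the realised fillings $\Delta$ of a given 3-cycle.

\begin{lemma}\label{G}
One has $G\le(1+0.3\epsilon)\tau$, and hence $Np_1^3G^2\le4/27$.
\end{lemma}
\begin{proof}
Let $F_h$ be the same maximum over fillings with at most $h$ triangles, and put $H_h=\E\max(F_h-1,0)$. Then $\E F_h=q_h+H_h$. We show by induction that $q_h\le\tau$ and $H_h\le0.3\epsilon\tau$. For $h=0$ both vanish.

A realised filling with at most $h+1$ triangles is either a single triangle, or witnesses the event $I_C$ for its core $C$. By (\ref{IC}) each $I_C$ has probability at most $1/N$, and
$$\sum_C\PP(I_C)\le\Phi(\tau)\le(1-\epsilon)\,5\tau/32.$$
These events are increasing, so Harris's inequality \cite[\S2.2]{JLR} gives
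$$1-q_{h+1}\ge(1-p_2)\prod_C(1-\PP(I_C))\ge(1-p_2)e^{-5\tau/32}=1-\tau.$$

Since $F_h$ takes no values in $(0,1)$, Lemma \ref{bk} shows that a core with $j$ interior vertices contributes at most $p_1^{3j}\big((q_h+H_h)^{2j+1}-q_h^{2j+1}\big)$ to $H_{h+1}$. We have $Np_1^3(q_h+H_h)^2\le4/27$ by induction, so (\ref{deriv}) gives
$$H_{h+1}\le(\mu-1)p_2+\Phi(q_h+H_h)-\Phi(q_h)\le0.1\epsilon\tau+\tfrac{37}{64}H_h\le0.3\epsilon\tau.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Consider a reduced marked complex with $f$ triangles, together with an injection of its vertices into $V$. Let $F$ be the largest value of $\mu^{f_2(Z)}$ over the marked $Z\subset Y$ having this reduction in this position. By Lemma \ref{bk}, $\E F\le p_1^{f_1}G^f$. The sum over all injections is at most
$$N^{f_0}p_1^{f_1}G^f=N^\chi(Np_1)^{L/2}(Np_1^3G^2)^{f/2}\le3^\kappa N^{\chi+bL}(4/27)^{f/2}.$$
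Now fix $(\chi,L^+,L^-)$ and sum over all reduced marked complexes with $f\le K$. By Lemma \ref{red}, if $c_0$ is small,
$$\E\sum F\le(2K)^{O(\kappa)}N^{\chi+bL}\le N^{\chi+bL+\kappa/100}\le N^{\varphi+(1+|\varphi|)/100}.$$
The last step uses $\chi+bL=\varphi-(L^++L^-)/30$ and $\kappa\le1+|\varphi|+2(L^++L^-)$. There are $O(K^3)$ triples $(\chi,L^+,L^-)$. By Markov's inequality, a.a.s.\ all of them satisfy
\begin{equation}\label{markov}
\sum F\le K^4N^{\varphi+(1+|\varphi|)/100}.
\end{equation}
Every $Z$ has a marking, so $\mu^{f_2(Z)}\le N^{2\max(1,\varphi(Z))}$ whenever $f_2(Z)\le K$. This proves (i).

For (ii), mark a triangle of $Z$ on each edge of the 4-cycle. The cycle then survives in the reduction, and a reduction contains $O(K^4)$ cycles of length 4. By (\ref{markov}) the number of 4-cycles in question is $O(K^{11}N^{1+4b+0.18})$. This is less than $N^{8b-1/10}$, because $4b\ge4/3$ and $c_0$ is small.
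\end{proof}

\section{An aspherical quotient}\label{squot}

This section involves no randomness. We keep the notation $b^\pm$, $\varphi$ and $K=R^7$, with $1/3\le b\le1/2$ and with $R$ larger than an absolute constant.

\begin{proposition}\label{quot}
Let $Y$ be a finite 2-complex with property {\rm (i)} of Proposition \ref{small}. Then there is a finite 2-complex $W$ containing the graph of $Y$ such that:

{\rm (a)} the inclusion of this graph extends to a map $Y\to W$;

{\rm (b)} each component of $W$ is aspherical;

{\rm (c)} each $4$-cycle of $Y$ which is null-homotopic in $W$ lies in a strongly connected $Z\subset Y$ with $f_2(Z)\le K$ and $\varphi(Z)\le1+4b^+$.
\end{proposition}

\subsection{Clusters}
Consider families of pairwise edge-disjoint strongly connected subcomplexes $\Gamma\subset Y$ with $f_2(\Gamma)\le K$ and $\varphi(\Gamma)\le1$. Choose such a family with the largest total number of triangles, and call its members {\it clusters}. By (i), each cluster has at most $R$ triangles. Edges and triangles of $Y$ lying in no cluster are {\it ordinary}. Form $\hat Y$ by removing the triangles of each cluster and attaching a cone, with a new apex, over its graph.

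Let $X$ be a set of ordinary triangles, and consider the clusters which contain an edge of $X$. Let $X^*\subset Y$ be the union of $X$ with these clusters, and $\hat X\subset\hat Y$ the union of $X$ with their cones. Call $X$ {\it linked} if $X^*$ is strongly connected, and {\it small} if $|X|\le R^5$. Define $l^\pm(X)$ as $L^\pm(X)$, but counting ordinary edges only. Let $d(X)$ be the sum of the degrees in $X$ of the cluster edges.

If $X$ is nonempty, small and linked, then
\begin{equation}\label{key}
1<\varphi(X^*)\le\chi(\hat X)+b^+l^+(X)-b^-\big(l^-(X)+d(X)\big).
\end{equation}
For the first inequality, note that $f_2(X^*)\le K$. If $\varphi(X^*)\le1$, we could replace the clusters inside $X^*$ by $X^*$ itself, contrary to maximality. For the second, note that $\chi(X^*)=\chi(\hat X)+\sum(\chi(\Gamma)-1)$. Each triangle added at a cluster edge lowers the contribution of that edge to $b^+L^+-b^-L^-$ by at least $b^-$. It remains to use $\varphi(\Gamma)\le1$.

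\begin{lemma}\label{redundant}
If $X$ is small and $H_2(\hat X)\ne0$, then the boundary of some $\sigma\in X$ is null-homotopic in $\hat X$ with the interior of $\sigma$ removed.
\end{lemma}
\begin{proof}
We may assume that $X$ is minimal with $H_2(\hat X)\ne0$. Each cluster edge lies in only one cone triangle, so a 2-cycle is determined by its ordinary triangles. Hence $\hat X$ has exactly one nonzero 2-cycle $Z$, it contains $X$, and $X$ is linked. Thus $\chi(\hat X)\le2$, $l^+=0$ and $l^-$ is even. Since $b^-\ge0.3$, inequality (\ref{key}) forces $\chi(\hat X)=2$ and $l^-+d\le3$.

In each cluster, the edges of odd degree in $X$ form a graph with all degrees even. This leaves three cases.
\begin{enumerate}
\item $d=0$. Then $Z=\hat X$, and all its edges have degree $2$, except possibly one of degree $4$.
\item $d=2$ and $l^-=0$. Then $X$ contains just one cluster edge, with degree $2$.
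\item $d=3$ and $l^-=0$. Then the cluster edges of $X$ form a 3-cycle in one cluster.
\end{enumerate}
In the last two cases all edges of $Z$ have degree $2$, and $\hat X$ is the union of $Z$ with one cone. The two meet in a contractible complex together with isolated vertices. So $\chi(Z)\ge\chi(\hat X)=2$ in all cases.

Glue the triangles of $Z$ in pairs along their edges. This gives a closed surface $\Sigma$ mapping onto $Z$, bijectively on triangles. It is connected, by uniqueness of $Z$. If all degrees are $2$, then $\chi(\Sigma)\ge\chi(Z)$. If an edge $vw$ has degree $4$, then the link of $v$ contains a figure eight, and we pair the triangles so as to separate its two circles. Then $\Sigma$ has one more edge and at least one more vertex than $Z$, and again $\chi(\Sigma)\ge\chi(Z)$. Hence $\Sigma$ is a sphere, and any $\sigma\in X$ will do.
\end{proof}

Starting from $\hat Y$, delete a triangle given by Lemma \ref{redundant} as long as some small set $X$ of remaining ordinary triangles has $H_2(\hat X)\neq0$. Let $W$ be the final complex. The deletions do not change fundamental groups. So the boundary of every triangle of $Y$ is null-homotopic in $W$, which proves (a).

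\begin{lemma}\label{expand}
Every small set $X$ of ordinary triangles of $W$ satisfies
$$l^+(X)-0.7\,l^-(X)\ge\frac{|X|}{14R}.$$
\end{lemma}
\begin{proof}
Both sides are additive over the maximal linked subsets of $X$, so let $X$ be nonempty and linked. As $H_2(\hat X)=0$, we have $\chi(\hat X)\le1$. By (\ref{key}), $l^+\ge1$ and $l^-\le(b^+/b^-)l^+\le\frac{11}9l^+$. So the left side is at least $l^+/7$. By (i) and (\ref{key}), $|X|\le R\varphi(X^*)\le2Rl^+$.
\end{proof}

\subsection{The isoperimetric inequality}
By a {\it diagram} we mean a van Kampen diagram or a spherical diagram over $W$, with each open cell mapped homeomorphically onto an open simplex. It is {\it reduced} if no two 2-cells sharing an edge map to the same triangle. Every null-homotopic loop bounds a reduced diagram. A 2-complex with no reduced spherical diagram is aspherical \cite{Ge}.

In place of Gromov's local-to-global principle we use the following consequence of the planar separator theorem \cite{LT}. A planar graph with $a$ vertices and maximal degree at most $3$ can be cut into components with at most $k$ vertices by deleting $O(a/\sqrt k)$ edges.

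\begin{lemma}\label{iso}
If a reduced diagram has $a$ two-dimensional cells and boundary length $\ell\ge0$, then $a\le120R^{9/4}\ell$.
\end{lemma}
\begin{proof}
First let $P$ be any set of at most $R^5$ of the 2-cells. Call a side of a cell of $P$ {\it free} if it is not shared with another cell of $P$. Let $s$ be the number of free sides, and $s(e)$ the number of those lying over an edge $e$. For an ordinary triangle $\sigma$ let $m(\sigma)$ be the number of cells of $P$ over it.

Fix an ordinary edge $e$, and let $m_1\ge m_2\ge\cdots$ be the multiplicities of the triangles containing it, completed by zeros. Since the diagram is reduced,
$$m_1\le s(e)+m_2+m_3+\cdots.$$
For $x\ge y\ge0$, concavity gives $(x+y)^{3/4}-x^{3/4}\le(2^{3/4}-1)y^{3/4}\le0.7\,y^{3/4}$. Applying this repeatedly we obtain
\begin{equation}\label{concave}
m_1^{3/4}-m_2^{3/4}-0.7\sum_{j\ge3}m_j^{3/4}\le s(e).
\end{equation}
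Put $X_t=\{\sigma:m(\sigma)^{3/4}>t\}$. The left side of (\ref{concave}) is exactly the contribution of $e$ to $\int_0^\infty(l^+(X_t)-0.7\,l^-(X_t))\,dt$. Lemma \ref{expand} therefore gives
$$\sum_\sigma m(\sigma)^{3/4}=\int_0^\infty|X_t|\,dt\le14Rs.$$
As $m(\sigma)\le R^5$, at most $14R^{9/4}s$ cells of $P$ lie over ordinary triangles. Every other cell lies over a cone triangle, and its base is either free or shared with a cell over an ordinary triangle. Hence $|P|\le60R^{9/4}s$.

Now apply the separator theorem, with $k=R^5$, to the dual graph of the diagram. Summing the last inequality over the components gives
$$a\le60R^{9/4}\big(\ell+O(aR^{-5/2})\big),$$
and the lemma follows since $R$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quot}]
Lemma \ref{iso} with $\ell=0$ gives (b).

Let $\gamma$ be a 4-cycle of $Y$ which is null-homotopic in $W$. By Lemma \ref{iso} it bounds a mod 2 chain with at most $480R^{9/4}\le R^5$ triangles. Take a minimal subchain with boundary $\gamma$. Its support is strongly connected, since $\gamma$ contains no smaller cycle. Let $X$ be its set of ordinary triangles.

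If $X$ is empty, then $\gamma$ lies in one cluster, which we take as $Z$. Otherwise $X$ is small and linked, $\gamma\subset X^*$, $l^+(X)\le4$ and $\chi(\hat X)\le1$. By (\ref{key}) we may take $Z=X^*$. This proves (c).
\end{proof}

\section{When is the fundamental group infinite?}\label{sB}

\begin{proof}[Proof of Theorem \ref{main} {\rm (B)}]
Take $c=c_0/2$ and condition on $V$. After decreasing $\epsilon$, we have $Np_1^3\tau^2\le\frac4{27}(1-\epsilon)$ with $N^{-c_0}\le\epsilon\le1/2$. Passing to subsequences, we may assume that $Np_1$ is bounded or tends to infinity. In the first case $Y$ has an isolated vertex and is disconnected, a.a.s. So let $Np_1\to\infty$.

By continuity there are $p_1'\ge p_1$ and $p_2'\ge p_2$ satisfying (\ref{sub}). Couple the corresponding complex $Y'$ with $Y$ so that $Y\subset Y'$ and, given $Y'$, each of its edges belongs to $Y$ independently with probability $p_1/p_1'$.

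Apply Propositions \ref{small} and \ref{quot} to $Y'$. A.a.s.\ we obtain a map $Y'\to W$ under which at most $81(Np_1')^4N^{-1/10}$ of the 4-cycles become null-homotopic. Given $Y'$, the expected number of these lying in $Y$ is at most $81(Np_1)^4N^{-1/10}$. On the other hand, $Y$ a.a.s.\ has $(1+o(1))(Np_1)^4/8$ cycles of length 4. So all but a proportion $o(1)$ of them are essential in $W$.

The fundamental group of a finite aspherical complex is torsion-free. Hence these cycles have infinite order in $W$, and therefore in $Y$.
\end{proof}

\section{When is the fundamental group trivial?}\label{sA}

Until the final proof we assume that
\begin{equation}\label{super}
Np_1^3\tau^2=\tfrac4{27}(1+\epsilon),\qquad 0<\epsilon\le1\mbox{ fixed}.
\end{equation}
Then $Np_1^3p_2^2\asymp1$, $p_1p_2=O(N^{-1/3})$ and $Np_1^2p_2\asymp(p_1p_2)^{-1}$. All discs in this section have bounded size, and implied constants may depend on the bound.

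\subsection{Overlapping discs}
Let $E\subset E'$ be complexes such that $E'$ has $k$ vertices, $e$ edges and $f$ triangles outside $E$. Put $\wt(E,E')=N^kp_1^ep_2^f$. This bounds the expected number of realised extensions of a given copy of $E$ to a copy of $E'$.

Let $\Delta$ be a triangulated disc and $E\supset\partial\Delta$ a subcomplex. The components $U$ of $\Delta-E$ are called {\it regions}. Let $\ell(U)\ge3$ be the number of pairs consisting of a triangle of $U$ and one of its sides lying in $E$. The open simplexes of $U$ satisfy $k-e+f=\chi(U)\le1$ and $3f=2e+\ell(U)$. Hence
\begin{equation}\label{wt}
\wt(E,\Delta)\asymp\prod_Up_1^{\ell(U)-3\chi(U)}\,p_2^{\ell(U)-2\chi(U)}.
\end{equation}
A region with $\ell=3$ and $\chi=1$ is {\it triangular}, and contributes $p_2$. Any other region contributes at most $p_1p_2^2=o(p_2)$. If all regions are triangular, then the graph of $E$ is the graph of a triangulation. In particular $q_h\asymp p_2$ for fixed $h\ge1$.

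\begin{lemma}\label{overlap}
Let $\Delta,\Delta'$ be fillings of one 3-cycle which have different cores and a common interior vertex. Then $\Delta'-(\Delta\cap\Delta')$ has a region which is not triangular.
\end{lemma}
\begin{proof}
Otherwise the graph of $\Delta\cap\Delta'$ is a maximal planar graph with at least four vertices. Its embedding with the given outer cycle is unique. So $\Delta$ and $\Delta'$ both subdivide the same triangulation with an interior vertex, and have the same core.
\end{proof}

\begin{lemma}\label{product}
Fix $h\ge1$, and let $\sigma_1,\dots,\sigma_m$ be distinct triangles of a core $C$ placed in $V$. They have separate realised fillings, with at most $h$ triangles each, with probability $(1+o(1))q_h^m$.
\end{lemma}
\begin{proof}
The upper bound follows from Lemma \ref{bk}. For the lower bound we use induction on $m$. With probability $q_h-O(p_2/N)$, the triangle $\sigma_m$ has a realised filling $\Delta_m$ of the permitted size which avoids the other vertices of $C$. By Harris's inequality and induction, with probability at least $(1-o(1))q_h^m$ there are both such a $\Delta_m$ and separate realised fillings $\Delta_1,\dots,\Delta_{m-1}$.

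It remains to discard the case in which $\Delta_m$ shares an interior vertex with an earlier filling. Let $E=\partial\Delta_m\cup\bigcup_{i<m}(\Delta_m\cap\Delta_i)$. If all regions of $\Delta_m-E$ were triangular, then $E$ would contain a connected set of interior vertices adjacent to all three vertices of $\sigma_m$. This set would lie in the interior of a single $\Delta_i$ with $i<m$, forcing $\sigma_i=\sigma_m$. So by (\ref{wt}) the expected number of such configurations is $O(p_2^{m-1}\cdot p_1p_2^2)=o(q_h^m)$.
\end{proof}

\subsection{Null-homotopic cycles of lengths three and four}

\begin{lemma}\label{grow}
There is $h=h(\epsilon)$ such that $Np_1^3q_h^2\ge\frac4{27}(1+\epsilon/10)$ for large $N$.
\end{lemma}
\begin{proof}
Fix $J$ and $h$. List the cores $C$ with a given boundary and at most $J$ interior vertices. Let $\Phi_J$ be $\Phi$ with the series $S$ truncated at degree $J$. By Lemma \ref{product}, $\sum_C\PP(I_C)=(1+o(1))\Phi_J(q_h)$.

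Let $B_C$ be the union of the events preceding $I_C$. Lemma \ref{bk} gives $\PP(I_C\cap B_C)\le\PP(I_C)\PP(B_C)+\eta_C$. Here $\eta_C$ is the probability that $I_C$ and an earlier event are witnessed by fillings with a common interior vertex. By Lemma \ref{overlap} and (\ref{wt}), $\sum\eta_C=O(p_1p_2^3)$. Induction along the list shows that no $I_C$ occurs with probability at most $\prod(1-\PP(I_C))+\sum\eta_C$. Therefore
\begin{equation}\label{rec}
q_{(2J+1)h}\ge1-(1-p_2)e^{-\Phi_J(q_h)}-o(p_2).
\end{equation}

Put $q_*=\tau/\sqrt{1+\epsilon}$, so that $Np_1^3q_*^2=4/27$ and $\Phi(q_*)=5q_*/32$. Put $\Psi(q)=1-(1-p_2)e^{-\Phi(q)}$. The definition of $\tau$ gives
$$\Psi(q_*)-q_*\ge\tfrac{27}{32}(\tau-q_*)\ge\epsilon\tau/5.$$
By (\ref{deriv}), $\Psi(q)-q$ is decreasing on $[0,q_*]$. Choose $J$ so that $\Phi-\Phi_J\le\epsilon\tau/20$ on this interval. Then (\ref{rec}) yields
$$q_{(2J+1)h}\ge\min(q_h,q_*)+\epsilon\tau/10$$
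for large $N$. After at most $10/\epsilon+2$ applications we reach $q_*+\epsilon\tau/10$.
\end{proof}

\begin{lemma}\label{four}
Fix $\delta>0$. Let $V_0,V_1$ be disjoint sets with $|V_0|=N$ and $|V_1|\ge\delta N$. Then a.a.s.\ at least $c_1(Np_1)^4$ of the $4$-cycles of $Y(V_0)$ are null-homotopic in $Y(V_0\cup V_1)$, where $c_1>0$ is an absolute constant.
\end{lemma}
\begin{proof}
Fix a large $M$ and take $h$ from Lemma \ref{grow}. By Lemma \ref{series} there is a fixed $j$ with $s_j(Np_1^3q_h^2)^j\ge2M$ for large $N$.

Given $u,a,v\in V_0$, consider the cores $C$ in $V_0$ with boundary $uav$ and $j$ interior vertices. Let $uva'$ be the triangle of $C$ on the side $uv$. Define $I'_C$ as $I_C$, but with no requirement on this triangle. If $I_C'$ occurs and $uav$ is a path in $Y(V_0)$, then $ua'v$ is a path homotopic to it.

Let $X$ count the events $I'_C$ that occur. By Lemma \ref{product}, $M\le\E X=O(1)$. Omitting the triangle $uva'$ divides (\ref{wt}) by $p_2$. So by Lemma \ref{overlap} the expected number of pairs of witnesses with different cores and a common interior vertex is $O(p_1p_2)=o(1)$. Hence a.a.s.\ the cores counted by $X$ have different vertices $a'$. Moreover $\E X(X-1)\le(\E X)^2+o(1)$ by Lemma \ref{bk}. Chebyshev's inequality gives $\PP(X<M/2)\le4/M+o(1)$.

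Call a path $uav$ {\it rich} if its homotopy class in $Y(V_0)$, relative to its ends, contains at least $M/2$ paths of length two. Put $D=Np_1^2$. The expected number of paths which are not rich is at most $5N^2D/M$. With probability at least $1-50/M$ there are at most $N^2D/10$ of them. Also, a.a.s.\ every pair in $V_0$ has $(1+o(1))D$ common neighbours. On these events, at least half of the pairs $u,v$ are joined by at least $D/2$ rich paths.

Condition on $Y(V_0)$ and fix such a pair. Its rich paths form at most $3D/M$ classes. Suppose that no homotopy class in $Y(V_0\cup V_1)$ contains $D/6$ of these paths. Then the old classes can be divided into two groups, each containing at least $D/6$ paths, with no homotopy between the groups.

Fix one such division. A vertex $z\in V_1$ creates a homotopy between the groups if it is adjacent to $u$ and $v$, and each group contains a path $uav$ for which $zau$ and $zav$ are triangles. These events are independent for different $z$. Each has probability at least
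$$p_1^2\big(1-e^{-p_1p_2^2D/6}\big)^2\ge c_2p_1^2,$$
with $c_2>0$ absolute. So the supposition has probability at most $2^{3D/M}e^{-c_2\delta D}$, which is $o(N^{-2})$ if $M$ is large.

Thus, with probability at least $1-50/M-o(1)$, half of all pairs are joined by $D/6$ mutually homotopic paths. This gives $c_1N^2D^2$ null-homotopic 4-cycles. Since $M$ is arbitrary, the lemma follows.
\end{proof}

\subsection{A pentagon with three holes}
Subdivide each face of the icosahedron into $100^2$ triangles in the standard way. Remove the open star of a vertex $o$ of degree $5$. This leaves a disc $\Delta$ bounded by a 5-cycle $\gamma$. Choose three edges at distance at least $10$ from each other and from $o$. Let $Q$ be obtained from $\Delta$ by removing these edges and the six triangles containing them. Then $Q$ has three square holes.

No 3-cycle encloses a hole, since every 3-cycle bounds a triangle. Further, $\gamma$ is the only cycle of length at most $5$ enclosing two holes. Indeed, such a cycle lies in a ball of radius $2$ of the subdivided icosahedron. This ball is a disc, and it meets at most one hole. So the cycle surrounds $o$, and has a vertex on each of the five subdivided edges issuing from $o$. These five vertices can form a cycle only if they are the neighbours of $o$.

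\begin{lemma}\label{safe}
If $\gamma\subset E\subset Q$ and $E\ne\gamma$, then $\wt(\gamma,E)\ge{\rm const}\cdot N^{1/3}$.
\end{lemma}
\begin{proof}
By (\ref{wt}), $\wt(\gamma,\Delta)\asymp p_1^2p_2^3$. So it suffices to prove that $\wt(E,\Delta)=O(p_1^3p_2^4)$.

Each hole lies in a region $U$ of $\Delta-E$. This region is enclosed by a cycle of length at most $\ell(U)$, so $\ell(U)\ge4$. If one of these regions has $\chi\le0$ or $\ell\ge6$, its factor in (\ref{wt}) is at most $p_1^3p_2^4$. Otherwise, a region containing two holes would be the whole interior of $\Delta$, which is excluded since $E\ne\gamma$. So there are three such regions, and they contribute at most $(p_1p_2^2)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (A)}]
We may assume that $\epsilon\le1$. Split $V$ into $V_0,V_1,V_2$ with $|V_1|=|V_2|=\lfloor\epsilon|V|/10\rfloor$, and now write $N=|V_0|$. There is $p_1'\le p_1$ for which (\ref{super}) holds with $\epsilon/2$ in place of $\epsilon$. In the next two paragraphs we use only a random subset of the edges, of density $p_1'$, and we write $p_1$ for $p_1'$.

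Expose $Y(V_0\cup V_1)$, and let $\mathcal F$ be the family of 4-cycles given by Lemma \ref{four}. A.a.s.\ each vertex of $V_0$ lies on $O(N^3p_1^4)$ cycles of length 4 in $V_0$. So $\mathcal F$ contains at least ${\rm const}\cdot(Np_1)^{12}$ vertex-disjoint triples. Fix a cyclic sequence of five distinct vertices in $V_2$. Consider the embeddings of $Q$ which send $\gamma$ to this sequence, the boundaries of the holes to members of $\mathcal F$, and all other vertices into $V_2$. Every triangle of $Q$, and every edge not on $\gamma$ or on a hole, then has an unexposed variable. The conditional expected number $\lambda$ of embeddings for which all these variables equal $1$ is at least ${\rm const}\cdot\wt(\gamma,Q)$.

Let $\Lambda$ be the conditional expected number of ordered pairs of realised embeddings, equal or not, which share an unexposed variable. Such embeddings share a vertex outside $\gamma$. Replacing $\mathcal F$ by all 4-cycles of $Y(V_0)$ bounds $\Lambda$ by a quantity which does not depend on the chosen sequence. By Lemma \ref{safe} this quantity has expectation $O(\wt(\gamma,Q)^2N^{-1/3})$. So a.a.s.\ $\Lambda\le\lambda^2N^{-1/4}$ for all sequences. By Janson's inequality \cite[Theorem 2.18]{JLR}, there is no realised embedding with conditional probability at most $\exp(-\lambda^2/\Lambda)\le\exp(-N^{1/4})$. A union bound shows that a.a.s.\ every 5-cycle of $Y(V_2)$ is null-homotopic in $Y$.

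We return to the full complex $Y$. Since $|V_2|p_1^2p_2\ge{\rm const}\cdot N^{1/3}$, the following hold a.a.s.
\begin{enumerate}
\item Any two vertices have a common neighbour in $V_2$.
\item Every edge lies in at least three triangles with third vertex in $V_2$.
\item The part of each vertex link spanned by $V_2$ is connected.
\end{enumerate}
The first two follow from the Chernoff bound. The graph in the third is a binomial random graph with mean degree at least ${\rm const}\cdot N^{1/3}$, so it is disconnected with probability $o(1/N)$.

By the first property $Y$ is connected. Given a loop, push each edge across a triangle with third vertex in $V_2$, and then replace each original vertex by a path in its link within $V_2$. This moves the loop into $Y(V_2)$. The graph of $Y(V_2)$ has diameter at most $2$, so its fundamental group is normally generated by cycles of length at most $5$. By the second property, each cycle of length $3$ or $4$ is homotopic to a 5-cycle of $Y(V_2)$. All of these are null-homotopic in $Y$, and so $Y$ is simply connected.
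\end{proof}

\end{document}
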